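\documentclass[11pt]{article}
\usepackage[toc,page]{appendix}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=17cm,textheight=24cm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\n}{\mathcal{N}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\Exp}[1]{\operatorname{e}^{#1}}
\newcommand{\Sine}{\operatorname{Sine}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\pv}{\operatorname{p.v.}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{pro}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}

\begin{document}
\title{$\beta$-deformed Toeplitz $\tau$-functions, Christoffel functions\\
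and $\Sine_\beta$ limits without the Szeg\H{o} condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $\tau$-functions of the Toeplitz lattice and their $\beta$-deformations are studied for an arbitrary finite positive measure on the unit circle, with Toda times that may be proportional to the degree $n$. A Miwa shifted quotient of $\tau$-functions takes the place of the diagonal Christoffel--Darboux kernel. For every $\beta>0$ it is proved that weak convergence of these kernels implies their convergence at almost every point where the weight and the limit density are positive. At the same points all correlation functions converge, on the scale $1/n$ fixed by the limit density, to those of the $\Sine_\beta$ process. No Szeg\H{o} condition, global or local, is assumed. In particular, the M\'at\'e--Nevai--Totik theorem holds for all $\beta>0$ and all almost everywhere positive weights. The main tools are a Remez type inequality for arbitrary measures and a local law derived from Lagrange polynomials.
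\end{abstract}
\tableofcontents

\section{Introduction}

This paper deals with the large degree behaviour of the $\tau$-functions that link orthogonal Laurent polynomials on the unit circle with Toda type hierarchies, and with their $\beta$-deformations. We ask what remains of the known asymptotics when nothing is assumed about the measure.

We first fix some notation. The circle $\T$ is identified with $\R/2\pi\Z$ through $z=\Exp{\im\theta}$, and functions and measures on $\T$ are regarded as periodic objects on $\R$. Throughout, $\d\mu=w\,\d\theta+\d\mu_s$ is the Lebesgue decomposition of a finite positive Borel measure on $\T$, with $w$ not almost everywhere zero. We write $P_y(t)=y/(\pi(t^2+y^2))$ for the Poisson kernel and $*$ for convolution on $\R$. A Nevanlinna function is a holomorphic function on the upper half-plane with non-negative imaginary part.

\'Alvarez-Fern\'andez and Ma\~nas \cite{afm} derived the orthogonal Laurent polynomials, their Christoffel--Darboux (CD) kernels $K^{[n]}$ and the Toeplitz lattice from the Gauss--Borel factorization of a moment matrix, and wrote the polynomials in terms of Miwa shifts of its principal minors $\tau^{(n)}$. These constructions need no regularity of the measure. The asymptotic theory is more demanding. M\'at\'e, Nevai and Totik \cite{mnt} proved that
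\begin{align}\label{mnt}
\lim_{n\to\infty}\frac1n\,w(\theta)K^{[n]}(\Exp{\im\theta},\Exp{\im\theta})=\frac1{2\pi}\qquad\text{for a.e. }\theta
\end{align}
under the Szeg\H{o} condition $\log w\in L^1$, and Totik \cite{totik1} treated regular measures on the line under a local Szeg\H{o} condition. Through Lubinsky's method \cite{lub1} such results give the sine kernel limit on the scale $1/n$ almost everywhere \cite{findley,totik2}. The role of the Szeg\H{o} condition is a long-standing question; see the survey \cite{lub2}. Eichinger, Luki\'c and Simanek \cite{els} obtained the sine kernel under a purely local hypothesis, but on a scale given by the CD kernel itself, whose growth is left undetermined.

The minor $\tau^{(n)}$ is an integral of the square of a Vandermonde determinant. When the exponent $2$ is replaced by $\beta>0$, the orthogonal polynomials disappear, and with them the extremal property of the CD kernel on which the proof of \eqref{mnt} rests. For $\d\mu=\d\theta$ the microscopic limit exists \cite{ks} and is the $\Sine_\beta$ process \cite{vv,nakano}, which we normalize to have intensity one. Universality of this limit for smooth external fields is the subject of \cite{bey,bfg,lsy}. It has recently been derived from loop equations, for rational $\beta$ in \cite{bh} and for all $\beta$, with Fisher--Hartwig singularities, in \cite{hp}. These works, like the local laws of \cite{bmp,peilen}, differentiate or transport the weight, which cannot be done for a general measure.

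We prove \eqref{mnt}, and the $\Sine_\beta$ limit on the explicit scale $1/n$, for every $\beta>0$ and without any Szeg\H{o} condition. The statement, Theorem \ref{main}, covers every $\mu$. The difficulty is that $\{w>0\}$ need not contain an arc, and $\log w$ need not be integrable on any arc. One must show that the regions where $w$ is very small do not change the density of points between the macroscopic and the microscopic scales.

Several ideas are borrowed. The averaging identity for Lagrange polynomials in \S\ref{lagrange} is a localized form of one used by Ameur \cite{ameur}, and by Ameur and Romero \cite{ar}, for planar Coulomb gases. The proof of Theorem \ref{remez} uses the classical Marcinkiewicz integral. The Gibbs property of $\Sine_\beta$ is due to \cite{dhlm}, and uniqueness among stationary Gibbs processes of finite energy is due to Assiotis \cite{assiotis}; see also \cite{ehl,cl}. Our limits are not known beforehand to be stationary, so we prove the variant that we need. It combines the slowly varying translations of Fr\"ohlich and Pfister \cite{fp}, for which compare \cite{as}, with a comparison of conditional measures in the spirit of \cite{bey}.

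The paper is organized in the following way. In \S\ref{tau} we introduce the deformed $\tau$-functions and state the main theorem. In \S\ref{local} we prove the Remez type inequality and the local law, which form the core of the work. In \S\ref{limits} we identify the microscopic limits and finish the proof. The more routine arguments are collected in Appendix \ref{proofs}.

\section{Deformed $\tau$-functions and their Christoffel--Darboux kernels}\label{tau}

In this section we define the objects of study and formulate the results. We fix $\beta>0$ and a real function $V\in C^{1,\alpha}(\T)$, with $0<\alpha<1$. The case of a fixed measure is $V=0$.

\subsection{Miwa shifts and correlation functions}

\begin{definition}
\begin{enumerate}
\item The deformed $\tau$-function is
\begin{align*}
\tau^{(n)}&:=\frac1{n!}\int F_n^\beta\,\d\mu^{\otimes n},&
F_n(\theta_1,\dots,\theta_n)&:=\prod_{i<j}\big|\Exp{\im\theta_i}-\Exp{\im\theta_j}\big|\prod_{j}\Exp{-nV(\theta_j)/2}.
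\end{align*}
The $\beta$-ensemble is the probability measure $F_n^\beta\,\d\mu^{\otimes n}/(n!\,\tau^{(n)})$.
\item The correlation functions and the mean density are
\begin{align*}
R_{n,k}(\theta_1,\dots,\theta_k)&:=\frac1{(n-k)!\,\tau^{(n)}}\int F_n^\beta\,\d\mu(\theta_{k+1})\cdots\d\mu(\theta_n),&
\d\nu_n&:=\frac1nR_{n,1}\,\d\mu .
\end{align*}
\end{enumerate}
\end{definition}

The functions $R_{n,k}$ are continuous and $\nu_n$ is a probability measure. In the notation of \cite{afm}, and up to a constant, the factor $\Exp{-\beta nV/2}$ is the Toda deformation $\exp\sum_j(t_{1j}z^j-t_{2j}z^{-j})$, with times $t_{2j}=-\bar t_{1j}$ proportional to $n$. Regarding $\tau^{(l)}$ as a function of the times, we have
\begin{align*}
R_{n,1}(\theta)=\Exp{-\beta nV(\theta)/2}\,
\frac{\tau^{(n-1)}\big(t-\frac\beta2[z^{-1}]_1+\frac\beta2[z]_2\big)}{\tau^{(n)}(t)},\qquad z=\Exp{\im\theta},
\end{align*}
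for $V$ of mean zero, since this Miwa shift multiplies the measure by $|\cdot-z|^\beta$. For $\beta=2$, $\tau^{(n)}$ is the principal minor of the moment matrix in any of the extended CMV orderings of \cite{afm}, and $R_{n,k}=\det(K^{[n]}(z_i,z_j))\prod_j\Exp{-nV(\theta_j)}$. Thus $1/R_{n,1}$ is the $\beta$-analogue of the Christoffel function.

\subsection{Almost everywhere asymptotics}

From now on $n$ runs through a sequence along which $\nu_n$ converges weakly to a measure $\nu$. By compactness, every sequence has such a subsequence. Let $\rho$ be the density of the absolutely continuous part of $\nu$.

\begin{theorem}\label{main}
For almost every $\theta$ such that $w(\theta)>0$ and $\rho(\theta)>0$ the following statements hold.
\begin{enumerate}
\item $\displaystyle\lim_n \frac1n\,w(\theta)R_{n,1}(\theta)=\rho(\theta)$.
\item For every $k\geq1$, the functions
\begin{align*}
r_{n,k}(x_1,\dots,x_k):=\Big(\frac{w(\theta)}{n\rho(\theta)}\Big)^kR_{n,k}\Big(\theta+\frac{x_1}{n\rho(\theta)},\dots,\theta+\frac{x_k}{n\rho(\theta)}\Big)
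\end{align*}
converge, locally uniformly on $\R^k$, to the $k$-point correlation function of $\Sine_\beta$.
\item On every bounded interval, the law of the point process $\{n\rho(\theta)(\theta_j-\theta)\}$ converges in total variation to that of $\Sine_\beta$.
\end{enumerate}
\end{theorem}

The limit $\nu$ is explicit when $\mu$ has the Bernstein--Markov property. This means that $\sup_{\operatorname{supp}\mu}|Q|\leq C_\varepsilon\Exp{\varepsilon\deg Q}\|Q\|_{L^2(\mu)}$ for every $\varepsilon>0$ and every polynomial $Q$.

\begin{cor}\label{regular}
If $\mu$ has the Bernstein--Markov property, then Theorem \ref{main} holds along all integers, and $\nu$ is the probability measure on $\operatorname{supp}\mu$ that minimizes $\iint\log|z-z'|^{-1}\d\nu\,\d\nu+\int V\d\nu$. If also $V=0$, it holds almost everywhere on $\{w>0\}$. In particular, if $V=0$ and $w>0$ almost everywhere, then for every $\beta>0$
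\begin{align*}
\lim_{n\to\infty}\frac1n\,w(\theta)R_{n,1}(\theta)=\frac1{2\pi}\qquad\text{for a.e. }\theta .
\end{align*}
\end{cor}
\begin{proof}See Appendix \ref{proofs}.\end{proof}

\paragraph{Observations}
\begin{enumerate}
\item Compactly supported measures on the real line are included. The substitution $x=\tan(\theta/2)$ turns a $\beta$-ensemble on $\R$ into one on $\T$. It subtracts $\log(1+x^2)$ from $V$ near the support and multiplies the measure by $(1+x^2)^{-\beta/2}$.
\item An exceptional set is unavoidable, since other limits occur at Fisher--Hartwig singularities \cite{hp}. We claim no rate of convergence, and nothing at points where $w\rho=0$.
\end{enumerate}

The only macroscopic information used in the proof is the following concentration property, which also holds for every $\mu$.

\begin{pro}\label{conc}
For every weak neighbourhood $\mathcal U$ of $\nu$ there is $c>0$ such that, for large $n$,
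$\PP\big(\frac1n\sum_j\delta_{\theta_j}\notin\mathcal U\big)\leq\Exp{-cn^2}$.
\end{pro}
\begin{proof}See Appendix \ref{proofs}.\end{proof}

\section{Weighted polynomials and the local law}\label{local}

Here we show that the density of points remains close to $n\rho$ on all scales down to $1/n$. To do so we bound the characteristic polynomial of the ensemble from above by a deterministic inequality, and from below by a probabilistic one.

\subsection{A Remez type inequality for arbitrary measures}

\begin{definition}
\begin{enumerate}
\item For $N\geq1$, $\mathcal S_N$ is the class of integrable functions $v:\T\to[-\infty,\infty)$ that are bounded above and satisfy $v(t)\leq P_y*v(t)+Ny$ for all $t$ and all $y>0$.
\item A point $\theta$ is \emph{admissible} if there are non-negative $\Psi,q\in L^1(\T)$ such that $\theta$ is a Lebesgue point of $q$,
\begin{align*}
\int_{\theta-\pi}^{\theta+\pi}\frac{\Psi(t)}{(t-\theta)^2}\,\d t<\infty,
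\end{align*}
and, for every $N\geq1$, every $v\in\mathcal S_N$ with $N\int_\T\Exp{v}\d\mu\leq1$ satisfies $v\leq N\Psi+q$ almost everywhere.
\end{enumerate}
\end{definition}

The next result takes the place of the Szeg\H{o} function.

\begin{theorem}\label{remez}
Almost every point of $\{w>0\}$ is admissible.
\end{theorem}
\begin{proof}
Let $\varepsilon>0$ be a small absolute constant. Given $\delta,h_0\in(0,1)$, put $F=\{w\geq\delta\}$ and $G=\R\setminus F$. Let $E$ be a non-empty closed periodic subset of $F$ such that
\begin{align*}
|G\cap[t-h,t+h]|\leq\varepsilon h,\qquad t\in E,\quad 0<h\leq h_0 .
\end{align*}
By the density theorem, countably many such sets cover almost all of $\{w>0\}$. It is therefore enough to treat almost every point of $E$.

\emph{A contraction.} Put $d(t)=\dist(t,E)$ and $G_0=\{t\in G:d(t)\leq h_0/2\}$. Then $|G_0\cap[t-h,t+h]|\leq6\varepsilon h$ whenever $h\geq d(t)$. Indeed, if $h\leq h_0/2$ the interval lies within $2h$ of a point of $E$. Otherwise we cover it by intervals of length $h_0/2$, and each of these that meets $G_0$ lies within $h_0$ of a point of $E$. It follows that $P_h*1_{G_0}(t)\leq C\varepsilon$ for $h\geq d(t)$. For periodic $g\geq0$ define
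\begin{align*}
T_1g(t)&:=\sup_{h>0,\ h\geq d(t)}P_h*(g1_{G_0})(t),&
T_2g(t)&:=\int_{G_0}\frac{d(s)g(s)}{(t-s)^2+d(t)^2}\,\d s .
\end{align*}
H\"older's inequality gives $T_1g\leq C\varepsilon^{1/3}(\mathcal M(g^{3/2}))^{2/3}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Hence $\|T_1g\|\leq C\varepsilon^{1/3}\|g\|$ in $L^2(\T)$. Since $(t-s)^2+d(s)^2\leq3((t-s)^2+d(t)^2)$, for periodic $f\geq0$ we have
\begin{align*}
\int_\T f\,T_2g\,\d t\leq3\pi\int_\T 1_{G_0}(s)\,g(s)\,(P_{d(s)}*f)(s)\,\d s .
\end{align*}
The convolution is at most $C\mathcal Mf(s)$, and it is at most $T_1f(s)$ if $f$ vanishes outside $G_0$. So $T:=T_1+T_2$ is monotone, subadditive and bounded on $L^2(\T)$, and $Tg$ depends only on $g1_{G_0}$. All constants so far are absolute, and we fix $\varepsilon$ so that
\begin{align}\label{contraction}
\|1_{G_0}Tg\|\leq\tfrac12\|1_{G_0}g\| .
\end{align}

\emph{A majorant.} Constants may now depend on $F$, $\delta$ and $h_0$. Let $v\in\mathcal S_N$ with $N\int\Exp v\d\mu\leq1$. The integral of $v_+1_F\leq\Exp v1_F$ over a period is at most $1/(N\delta)$. Therefore
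\begin{align}\label{subm}
v_+(t)\leq Ny+C+P_y*(v_+1_G)(t),\qquad y\geq1/N .
\end{align}
Since $\sup P_1*1_G<1$, the choice $y=1$ gives $\sup v_+\leq CN$. Next take $y=y(t):=d(t)+1/N$. We have $P_{y(t)}*1_{G\setminus G_0}(t)\leq Cy(t)$, because either $y(t)\geq h_0/4$ or $\dist(t,G\setminus G_0)\geq h_0/4$. Thus \eqref{subm} gives
\begin{align*}
v_+(t)\leq C_1Ny(t)+P_{y(t)}*(v_+1_{G_0})(t).
\end{align*}
Using $1/N\leq y(t)$, we find that the bounded function $g(t)=v_+(t)/(Ny(t))$ satisfies
\begin{align*}
g(t)\leq C_1+\frac1\pi\int_{G_0}\frac{(d(s)+1/N)\,g(s)}{(t-s)^2+y(t)^2}\,\d s\leq C_1+Tg(t).
\end{align*}
Iteration and \eqref{contraction} show that $g\leq q_0:=\sum_{j\geq0}(1_{G_0}T)^jC_1$ almost everywhere on $G_0$, with $q_0\in L^2(\T)$. Hence $g\leq q:=C_1+Tq_0\in L^2(\T)$. This says that $v\leq N\Psi+q$, where $\Psi(t):=d(t)q(t)$, and neither $\Psi$ nor $q$ depends on $N$ or $v$.

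Finally, $\int_E(t-\theta)^{-2}\d\theta\leq2/d(t)$. By Fubini's theorem, the integral of $\int_{\theta-\pi}^{\theta+\pi}\Psi(t)(t-\theta)^{-2}\d t$ over one period of $E$ is at most $2\int_\T q$. So almost every $\theta\in E$ is admissible.
\end{proof}

We now fix an admissible point with $w(\theta)\rho(\theta)>0$ that is also a Lebesgue point of $\mu$ and $\nu$. By this we mean that $|\mu-w(\theta)\d t|$ and $|\nu-\rho(\theta)\d t|$ give mass $o(h)$ to $[\theta-h,\theta+h]$. It suffices to prove Theorem \ref{main} at such points.

We rotate so that $\theta=0$, write $\rho=\rho(0)$, and enlarge $\Psi$ so that $\Psi(t)\geq|t|^{1+\alpha}$ on $[-\pi,\pi]$. Constants $C$ may depend on all these data and on an exponent $A>2$ introduced below. They do not depend on $n$, $L$ or $r$. To localize near $0$ we use the weights
\begin{align*}
W_h(t):=\frac{h^2}{h^2+4\sin^2(t/2)},\qquad \frac1n\leq h\leq1 .
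\end{align*}

\begin{pro}\label{poly}
Let $p(z)$ be a product of at most $n$ factors $2\sin\frac{z-a}2$ with real $a$, and put $f=|p|\Exp{-nV/2}$ on $\R$.
\begin{enumerate}
\item If $0\leq\gamma\leq1+\beta$ and $\Exp{\beta m}=n\int_\T f^\beta W_h^\gamma\,\d\mu$, then for almost every $t\in[-\pi,\pi]$
\begin{align}\label{upper}
\log f(t)-m\leq C\big(n\Psi(t)+q(t)+\log(2+n|t|)\big).
\end{align}
\item For $D\geq1$, large $n$ and $|t|,|t'|\leq D/n$,
\begin{align}\label{holder}
f(t)^\beta+\frac{|f(t)^\beta-f(t')^\beta|}{|n(t-t')|^{\min(\beta,1)}}\leq C_D\,n\int_\T f^\beta W_{1/n}\,\d\mu .
\end{align}
\end{enumerate}
\end{pro}
\begin{proof}See Appendix \ref{proofs}.\end{proof}

\subsection{Lagrange polynomials}\label{lagrange}

The points of the ensemble are almost surely distinct. We take $\theta_j\in(-\pi,\pi]$ and write $\Theta=\{\theta_j\}+2\pi\Z$.

\begin{definition}
\begin{enumerate}
\item We denote
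\begin{align*}
p(z)&:=\prod_j2\sin\frac{z-\theta_j}2,&
f_j(t)&:=\Exp{-nV(t)/2}\prod_{i\neq j}\Big|2\sin\frac{t-\theta_i}2\Big|,&
s(z)&:=\frac n2V'(0)-\frac{p'(z)}{p(z)} .
\end{align*}
\item For $1\leq L\leq n$ put $h=L/n$ and $\n(L):=\sum_jW_h(\theta_j)$. We consider two conditions:
\begin{itemize}
\item[$(H_L)$] $\n(L)\leq20\rho L$, and $\Theta$ meets both $[h,2h]$ and $[-2h,-h]$;
\item[$(F_L)$] $n\int_\T f_j^\beta W_h\,\d\mu\leq L^Af_j(\theta_j)^\beta$ for every $j$ with $|\theta_j|\leq2h$.
\end{itemize}
\end{enumerate}
\end{definition}

The function $s$ is a Nevanlinna function, with $\Im s(z)=\sum_{x\in\Theta}\Im z/|x-z|^2$. In particular,
\begin{align}\label{count}
\n(L)\leq3h\Im s(\im h).
\end{align}
Condition $(F_L)$ bounds the weighted Lagrange polynomials $f_j/f_j(\theta_j)$. It holds with high probability, however small $w$ may be.

\begin{pro}\label{fekete}
The probability that $\n(L)\leq20\rho L$ while $(F_L)$ fails is at most $CL^{2-A}$.
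\end{pro}
\begin{proof}
Let $\chi_j$ be the indicator of $\sum_{i\neq j}W_h(\theta_i)\leq20\rho L$. Given the other points, $\theta_j$ has law $f_j^\beta\d\mu/\int f_j^\beta\d\mu$. Hence
\begin{align*}
\E\Big[\chi_j1_{|\theta_j|\leq2h}\frac{\int f_j^\beta W_h\d\mu}{f_j(\theta_j)^\beta}\Big]
\leq\mu([-2h,2h])\,\E\Big[\chi_j\frac{\int f_j^\beta W_h\d\mu}{\int f_j^\beta\d\mu}\Big]
\leq Ch\,\E[\chi_jW_h(\theta_j)] .
\end{align*}
Since $\sum_j\chi_jW_h(\theta_j)\leq20\rho L+1$, the sum over $j$ is at most $CL^2/n$. Markov's inequality at the level $L^A/n$ gives the result.
\end{proof}

\subsection{The local law}

From here on the scales $L$ and $L'$ are powers of two. The following lemma is deterministic.

\begin{lemma}\label{det}
Let $0<r\leq1/8$ and $2\leq L\leq nr$. Suppose that $(H_{L'})$ and $(F_{L'})$ hold for $L\leq L'\leq4nr$. Then there is $\kappa\in\R$ such that, for $|z|\leq r/2$ and $\Im z\geq1/(n\rho)$,
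\begin{align}\label{detbound}
|s(z)-\im\kappa|\leq C\int_{-r}^r\frac{n\Psi(t)+q(t)+\log(L+n|t|)+L(L/n)^\alpha}{|t-z|^2}\,\d t+\frac{Cn|z|}{r^3}.
\end{align}
\end{lemma}
\begin{proof}
Define $m$ and $u$ by
\begin{align*}
\Exp{\beta m}&=n\int_\T|p|^\beta\Exp{-\beta nV/2}W_{L/n}^{1+\beta/2}\,\d\mu,&
u(t)&=\log|p(t)|-\frac n2\big(V(0)+V'(0)t\big)-m .
\end{align*}

\emph{Upper bound.} By \eqref{upper} and Taylor's formula, $u\leq C(n\Psi+q+\log(2+n|t|))$ on $[-\pi,\pi]$. Since $m\leq Cn$ and $\log|p|$ has mean zero, we also have $\int_{-\pi}^\pi u\geq-Cn$. Hence $\int_{-\pi}^\pi|u|\leq Cn$. As $u(t+2\pi)-u(t)=O(n)$, it follows that
\begin{align}\label{far}
\int_{|t|>r}\frac{|u(t)|}{|t|^3}\,\d t\leq\frac{Cn}{r^3}.
\end{align}

\emph{Lower bound.} Let $|t|\leq r$ and $t\notin\Theta$. Let $L'$ be the least scale with $L'\geq\max(L,n|t|)$, and put $h=L'/n$. By $(H_{L'})$, the neighbours $a<t<b$ of $t$ in $\Theta$ lie in $[-2h,2h]$. If $\theta_j\in\{a,b\}$, then $|2\sin\frac{x-\theta_j}2|\leq3hW_h(x)^{-1/2}$ for all real $x$. Since $W_{L/n}\leq W_h$, condition $(F_{L'})$ gives $\Exp{\beta m}\leq(3h)^\beta(L')^Af_j(\theta_j)^\beta$. In other words,
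\begin{align*}
\log|p'(\theta_j)|\geq\log n+m+\frac n2V(\theta_j)-C\log L' .
\end{align*}
The function $\log|p(x)|-\log\big(4\sin\frac{x-a}2\sin\frac{b-x}2\big)$ is concave on $[a,b]$. Its value at either endpoint is $\log|p'|-\log(2\sin\frac{b-a}2)$. Comparing it with its chord, we obtain
\begin{align*}
u(t)\geq\log\big(n\dist(t,\Theta)\big)-C\log L'-Cnh^{1+\alpha}.
\end{align*}
Here $\log L'\leq C\log(L+n|t|)$ and $nh^{1+\alpha}\leq C(n\Psi(t)+L(L/n)^\alpha)$.

The first term is controlled on average. Let $I$ be an interval of length $1/n$ containing $t$. By the conditions $(H)$, at most $k=C(L+n|t|)$ points of $\Theta$ lie within $1/n$ of $I$. For $\lambda\leq1$, the proportion of $I$ on which $n\dist(\cdot,\Theta)<\lambda$ is at most $2k\lambda$. So the negative part of $\log(n\dist(\cdot,\Theta))$ has mean at most $1+\log2k$ on $I$. Moreover, $|t-z|^{-2}$ varies by a bounded factor on $I$. Together with the upper bound, this shows that $\int_{-r}^r|u(t)|\,|t-z|^{-2}\d t$ is bounded by the first term on the right of \eqref{detbound}.

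\emph{Conclusion.} We have $\log|p(x+\im y)|=ny/2+P_y*\log|p|(x)$. We differentiate this identity and use $\int_\R(t-z)^{-2}\d t=0$ and $\pv\int_\R t(t-z)^{-2}\d t=\pi\im$, with the principal value taken at infinity. This gives
\begin{align*}
s(z)=\frac{\im n}2+\frac\im\pi\pv\int_\R\frac{u(t)}{(t-z)^2}\,\d t .
\end{align*}
Set $\kappa=\frac n2+\frac1\pi\pv\int_{|t|>r}u(t)t^{-2}\d t$. For $|t|>r$ we have $|(t-z)^{-2}-t^{-2}|\leq C|z|\,|t|^{-3}$, and \eqref{far} completes the proof.
\end{proof}

We can now descend through the scales. We use the notation
\begin{align*}
S_n(\zeta)&:=\frac1{n\rho}\,s\Big(\frac\zeta{n\rho}\Big),&
\omega(r)&:=r^\alpha+\int_{-r}^r\frac{\Psi(t)}{t^2}\,\d t+|P_{r^4}*\nu(0)-\rho| .
\end{align*}
The poles of $S_n$ are the rescaled points, and $\omega(r)\to0$ as $r\to0$.

\begin{theorem}\label{locallaw}
\begin{enumerate}
\item Let $r$ be small and $L$ large, and let $\mathcal K\subset\{\Im\zeta\geq1\}$ be compact. As $n\to\infty$, with probability at least $1-CL^{2-A}-o(1)$,
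\begin{align}\label{ll}
|S_n(\zeta)-\im\pi|\leq C\,\frac{\log(L+|\zeta|)}{\Im\zeta}+C_{\mathcal K}\,\omega(r)+o(1),\qquad\zeta\in\mathcal K .
\end{align}
\item For every $k$, $\sup_n\E\,\n(1)^k<\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $L\leq nr^4$, and let $\Omega$ be the event on which the following hold:
\begin{itemize}
\item[(a)] $(H_{L'})$ for $nr^4/2\leq L'\leq4nr$;
\item[(b)] $|n^{-1}\Im s(\im r^4)-\pi P_{r^4}*\nu(0)|\leq r$;
\item[(c)] for $L\leq L'\leq4nr$, the bound $\n(L')\leq20\rho L'$ implies $(F_{L'})$.
\end{itemize}
For small $h$ we have $\int W_h\d\nu\leq10\rho h$ and $\nu(\pm(h,2h))\geq\rho h/2$. So, for small fixed $r$, (a) and (b) hold when the empirical measure lies in a suitable neighbourhood of $\nu$. By Propositions \ref{conc} and \ref{fekete}, for $n\geq n(r)$,
\begin{align}\label{Omega}
\PP(\Omega)\geq1-CL^{2-A}-\Exp{-c(r)n^2}.
\end{align}

We claim that on $\Omega$ the conditions $(H_{L'})$ and $(F_{L'})$ hold for all $L\leq L'\leq4nr$. Suppose that they hold for $L'\geq M$, where $M$ is a scale with $L\leq M\leq nr^4$. By (a) and (c), this is true for the largest such $M$. Apply Lemma \ref{det} at the scale $M$, in the region
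\begin{align*}
|\Re z|\leq4\Im z,\qquad \frac M{4n}\leq\Im z\leq r^4 .
\end{align*}
There $|t-z|\geq c(|t|+|z|)$, and the averages of $q$ over intervals centred at $0$ are bounded. Therefore
\begin{align*}
\frac1n|s(z)-\im\kappa|\leq C\omega(r)+C\,\frac{\log(M+n\Im z)}{n\Im z}.
\end{align*}
Taking $z=\im r^4$ and using (b), we obtain for $n\geq n(r)$
\begin{align}\label{kappa}
|\kappa/n-\pi\rho|\leq C\omega(r).
\end{align}
Consequently $|s(z)/n-\im\pi\rho|\leq C(\omega(r)+M^{-1}\log M)$ throughout the region. The right side is as small as we wish if $r$ is small and $L$ is large.

Put $h=M/(2n)$. By \eqref{count}, $\n(M/2)\leq20\rho M/2$. Also, the Nevanlinna function $\zeta\mapsto s(h\zeta)/n$ is close to $\im\pi\rho$ on $|\zeta-\im|\leq1/2$. If Nevanlinna functions converge to $\im\pi\rho$ on a disc, their representing measures converge vaguely to $\rho\,\d x$. So sufficient closeness forces poles in both $[1,2]$ and $[-2,-1]$. This proves $(H_{M/2})$, and (c) gives $(F_{M/2})$ if $M/2\geq L$. The claim follows by induction.

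Now fix $L$ and apply \eqref{detbound} and \eqref{kappa} at the scale $L$, with $z=\zeta/(n\rho)$. After division by $n\rho$, the term with $\Psi$ is at most $C_{\mathcal K}\omega(r)$, since $|t-z|\geq c_{\mathcal K}|t|$. The term with $q$ is at most $C/\Im\zeta+o(1)$, since $0$ is a Lebesgue point of $q$. The logarithmic term is at most $C\log(L+|\zeta|)/\Im\zeta$, and the remaining terms tend to zero. This proves \eqref{ll}.

For the second part take $A=k+3$ and fix $r$. On $\Omega$ we have $\n(1)\leq\n(L)\leq20\rho L$, while $\n(1)\leq n$ always. Summing \eqref{Omega} over the scales $L\leq nr^4$ bounds the $k$-th moment.
\end{proof}

\section{Microscopic limits}\label{limits}

In this section we show that all limits of the rescaled ensemble share two properties, and that only one point process has them.

\subsection{Rigidity and the Gibbs property}

We label a configuration $X=\{x_k\}_{k\in\Z}\subset\R$ in increasing order, with $x_{-1}<0\leq x_0$. The symbol $\pv\sum$ means the limit of the sums over $|k|\leq M$.

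\begin{definition}
A point process $X$ is a \emph{rigid $\beta$-gas} if it has the following two properties.
\begin{itemize}
\item[(R)] For some $C$ and all $L\geq2$, with probability at least $1-CL^{-3}$, we have $|x_k-k|\leq C\log^2(L+|k|)$ for all $k\in\Z$.
\item[(G)] Let $B=(-R,R)$, with $R>0$ outside a countable set. Given $X\setminus B$ and the number $l$ of points in $B$, these points have a density on $B^l$ proportional to
\begin{align}\label{gibbs}
\prod_{i<j}|\xi_i-\xi_j|^\beta\exp\Big(-\beta\sum_i\int_0^{\xi_i}S_B(x)\,\d x\Big),\qquad
S_B(x):=\pv\sum_{x_k\notin B}\frac1{x_k-x}.
\end{align}
\end{itemize}
\end{definition}

\begin{pro}\label{limit}
Every subsequence has a further subsequence along which $\{n\rho\,\theta_j\}$ converges to a rigid $\beta$-gas, in total variation on each bounded interval.
\end{pro}
\begin{proof}See Appendix \ref{proofs}.\end{proof}

\subsection{Uniqueness}

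\begin{lemma}\label{stat}
A rigid $\beta$-gas is simple and stationary, and has intensity one.
\end{lemma}
\begin{proof}
Simplicity follows from (G). Fix $a\in\R$ and a smooth function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For large $\ell$ put $\phi(x)=a\chi(\log|x|/\log\ell)$. Then $|\phi'|\leq1/2$, and the maps $T_\pm(x)=x\pm\phi(x)$ are diffeomorphisms of $B$ when $R>\ell^2$.

Let $J_\pm(X)$ be the density \eqref{gibbs} at $T_\pm X$, multiplied by the Jacobian and divided by the density at $X$. For bounded measurable $g$, a change of variables gives
\begin{align}\label{change}
\E[J_\pm\,g(T_\pm X)]=\E\,g(X).
\end{align}
Put $D_{ij}=(\phi(x_i)-\phi(x_j))/(x_i-x_j)$ and $D_{ii}=\phi'(x_i)$. Then
\begin{align*}
J_+J_-=\prod_{i<j}(1-D_{ij}^2)^\beta\prod_i(1-D_{ii}^2),
\end{align*}
where the indices run over $\Z$.

If $1+|x_i|\in[2^k,2^{k+1})$ and $1+|x_j|\in[2^l,2^{l+1})$ with $k\leq l$, then $|D_{ij}|\leq C(1+l-k)2^{-l}/\log\ell$. Also, $D_{ij}=0$ unless $k\leq C\log\ell$. By (R), the $k$-th of these shells contains at most $C(X)2^k$ points, with $C(X)$ almost surely finite. Hence $\sum_{i,j}D_{ij}^2\leq C'(X)/\log\ell$, and $J_+J_-\to1$ almost surely as $\ell\to\infty$.

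As $\E J_\pm=1$, we get $\E(\sqrt{J_+}-\sqrt{J_-})^2=2-2\E\sqrt{J_+J_-}\to0$. So $J_+\to1$ in probability, and therefore in $L^1$. If $g$ depends only on a bounded interval, then $g(T_+X)=g(X+a)$ for large $\ell$, and \eqref{change} gives $\E g(X+a)=\E g(X)$. The intensity is one by (R).
\end{proof}

We shall use the Brascamp--Lieb inequality \cite{bl}. It states that if a probability measure on an open convex set has density proportional to $\Exp{-H}$, with positive definite Hessian $H''$, then $\Var F\leq\E\langle(H'')^{-1}\nabla F,\nabla F\rangle$.

\begin{theorem}\label{unique}
Every rigid $\beta$-gas has the law of $\Sine_\beta$.
\end{theorem}
\begin{proof}
Proposition \ref{limit}, with $\d\mu=\d\theta$ and $V=0$, shows that $\Sine_\beta$ is a rigid $\beta$-gas. So let $X$ and $\tilde X$ be two independent rigid $\beta$-gases. By Lemma \ref{stat} it is enough to show that the gaps $g_k=x_{k+1}-x_k$ have the same law under the two Palm measures. Fix $f\in C_c^1((0,\infty)^m)$. Let $M$ be a large integer and put $\Lambda=\log^2M$.

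\emph{Conditioning.} We condition on the exterior points $x_k$, $k\notin[1,M]$, and set
\begin{align*}
y_k=\lambda(x_k-x_0),\qquad \lambda=\frac{M+1}{x_{M+1}-x_0}.
\end{align*}
By (G) with large $R$, the conditional law of $(y_1,\dots,y_M)$ on the simplex $0<y_1<\dots<y_M<M+1$ has density proportional to
\begin{align*}
\prod_{0\leq i<j\leq M+1}(y_j-y_i)^\beta\prod_{i=1}^M\Exp{-\Phi(y_i)},\qquad
\Phi'(t)=\beta\pv\sum_{k\notin[0,M+1]}\frac1{y_k-t}.
\end{align*}
The function $\Phi$ is convex. We define $\tilde\Phi$ from $\tilde X$ in the same way.

Let $\mathcal E$ be the event that, for both processes, the exterior points obey (R) with $L=M$ and $g_{-1},g_{M+1}\geq1/\log M$. This event depends only on the exterior points. The law of $(g_k)$ has density $g_{-1}$ with respect to its Palm law, and the latter is shift invariant. Hence $\PP(g_k<\delta)\to0$ as $\delta\to0$, uniformly in $k$, and so $\PP(\mathcal E)\to1$.

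\emph{The two fields are close.} On $\mathcal E$ we have $|\lambda-1|\leq C\Lambda/M$. For $0<t<M+1$ put $d=\min(t,M+1-t)$. We compare the sum defining $\Phi'(t)$ with the one in which $y_k$ is replaced by $k$.

For $|k|\leq3M$ we have $|y_k-k|\leq C_1\Lambda$. The terms with $|k-t|\geq2C_1\Lambda$ contribute a total difference $O(\Lambda/(1+d))$. There are $O(\Lambda)$ other terms, each of size $O(\log M)$, and they occur only if $1+d\leq2C_1\Lambda$. For $|k|>3M$ we have $y_k=\lambda k+O(\log^2|k|)$, and pairing $k$ with $-k$ gives a total difference $O(\Lambda/M)$. The same bounds hold for $\tilde\Phi$. Thus $|\tilde\Phi'-\Phi'|\leq C\Lambda^3/(1+d)$ and
\begin{align}\label{fields}
\int_0^{M+1}|\tilde\Phi'-\Phi'|\,\d t\leq C\Lambda^4 .
\end{align}

\emph{Interpolation.} For $0\leq\sigma\leq1$ let $\E_\sigma$ and $\Var_\sigma$ refer to the law on the simplex with field $(1-\sigma)\Phi+\sigma\tilde\Phi$. Put $U=\sum_{i=1}^M(\tilde\Phi-\Phi)(y_i)$. Then $\frac{\d}{\d\sigma}\E_\sigma F=-\operatorname{Cov}_\sigma(F,U)$ for bounded $F$, and in particular $\int_0^1\Var_\sigma U\,\d\sigma=\E_0U-\E_1U$.

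Integrate by parts against the counting function of the $y_i$. By \eqref{fields}, $U$ differs from its value at $y_i=i$ by at most $C\Lambda^4(1+\max_{1\leq i\leq M}|y_i-i|)$. This maximum never exceeds $M$, so by (R) its expectation is $O(\Lambda)$ for both processes. Therefore
\begin{align}\label{varU}
\E\Big[1_{\mathcal E}\int_0^1\Var_\sigma U\,\d\sigma\Big]\leq C\Lambda^5 .
\end{align}

Put $\gamma_k=y_{k+1}-y_k$ and $F=M^{-1}\sum_{k=0}^{M+1-m}f(\gamma_k,\dots,\gamma_{k+m-1})$. In a direction $v$, with $v_0=v_{M+1}=0$, the Hessian of minus the logarithm of the interpolated density is at least $\beta\sum_{k=0}^M(v_{k+1}-v_k)^2/\gamma_k^2$. The Brascamp--Lieb inequality gives
\begin{align*}
\Var_\sigma F\leq\frac1\beta\,\E_\sigma\sum_{k=0}^M\gamma_k^2\Big(\frac{\partial F}{\partial\gamma_k}\Big)^2\leq\frac{C_f}M .
\end{align*}
From \eqref{varU} and the Cauchy--Schwarz inequality we conclude that
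\begin{align*}
|\E F(X)-\E F(\tilde X)|\leq C_f(\Lambda^5/M)^{1/2}+C_f\,\PP(\mathcal E^c)\longrightarrow0 .
\end{align*}
On the other hand, $\lambda\to1$ in probability and $\#(X\cap[0,M))/M\to1$ in $L^1$. So $\E F(X)$ tends to the Palm expectation of $f(g_0,\dots,g_{m-1})$, and likewise for $\tilde X$. The two Palm laws agree.
\end{proof}

\subsection{Convergence of the kernels}

\begin{proof}[Proof of Theorem \ref{main}]
The third statement follows from Proposition \ref{limit} and Theorem \ref{unique}.

Let $\mu_n$ be the image of $n\rho\,\mu/w(0)$ under $t\mapsto n\rho t$. Since $0$ is a Lebesgue point of $\mu$, $\mu_n$ tends to Lebesgue measure in total variation on bounded intervals. The $k$-th factorial moment measure of the rescaled ensemble is $r_{n,k}\,\d\mu_n^{\otimes k}$. By the second part of Theorem \ref{locallaw}, the number of points in a bounded interval has bounded moments of every order. So these measures converge vaguely to the factorial moment measures of $\Sine_\beta$.

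As a function of any one variable, $F_n$ is a constant multiple of a function $f$ as in Proposition \ref{poly}. We apply \eqref{holder} in each of the first $k$ variables in turn, and integrate over the others. On compact sets, both $r_{n,k}$ and its H\"older quotients in each variable are then bounded by a constant times
\begin{align*}
\int R_{n,k}\prod_{i=1}^kW_{1/n}(\theta_i)\,\d\mu^{\otimes k}\leq\E\,\n(1)^k\leq C_k .
\end{align*}
By the Arzel\`a--Ascoli theorem, $r_{n,k}$ converges locally uniformly to the continuous density of the limiting factorial moment measure. This is the second statement. The first is the case $k=1$, $x_1=0$, since $\Sine_\beta$ has intensity one.
\end{proof}

\begin{appendices}
\section{Proofs}\label{proofs}

\paragraph{Proof of Corollary \ref{regular}}
The Bernstein--Markov inequality also holds in $L^\beta(\mu)$. For $\beta>2$ this follows from H\"older's inequality, and for $\beta<2$ from $\|Q\|_2^2\leq\|Q\|_\infty^{2-\beta}\|Q\|_\beta^\beta$. Approximating $\Exp{-V/2}$ uniformly by moduli of polynomials, we obtain it for $|Q|\Exp{-nV/2}$ with $\deg Q\leq n$, with constant $\Exp{o(n)}$. Applied in each variable, it gives $n!\,\tau^{(n)}\geq\Exp{-o(n^2)}\max F_n^\beta$, the maximum being over $(\operatorname{supp}\mu)^n$.

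Hence $F_n\geq\Exp{-o(n^2)}\max F_n$ with probability tending to one. The empirical measures of such asymptotically extremal configurations converge to the weighted equilibrium measure; see \cite[Theorem III.1.3]{saff} and its proof. For $V=0$ this measure is the balayage of $\d\theta/2\pi$ onto $\operatorname{supp}\mu$, so $\rho\geq1/2\pi$ almost everywhere on the support. Finally, if $w>0$ almost everywhere on $\T$, then $\mu$ has the Bernstein--Markov property by the Erd\H{o}s--Tur\'an criterion \cite[Theorems 3.2.3 and 4.1.1]{st}.

\paragraph{Proof of Proposition \ref{conc}}
Take two independent samples $Y$ and $Z$, and order their union as $t_1\leq\dots\leq t_{2n}$ within a period. Suppose first that the $t_i$ are distinct. Put $\sigma_i=1$ on $Y$ and $\sigma_i=-1$ on $Z$, and let $H(t)=\sum_{t_i\leq t}\sigma_i$. Let $Y^*,Z^*,H^*$ correspond in the same way to $\sigma_i^*=(-1)^i$. For a smooth periodic kernel $k$, two integrations by parts give
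\begin{align*}
\sum_{i,j}\sigma_i\sigma_jk(t_i-t_j)=\frac12\iint k''(s-t)(H(s)-H(t))^2\,\d s\,\d t .
\end{align*}
Subtract the same identity for $\sigma^*$. The terms $i=j$ cancel, and the new integrand vanishes near $s=t$. We may therefore take $k(t)=-\log|2\sin\frac t2|$, smoothed near $0$. Away from $0$ it satisfies $k''\geq1/4$.

The integer $H(s)-H(t)$ has the same parity as $H^*(s)-H^*(t)\in\{0,\pm1\}$. So the difference of their squares is non-negative, and is at least $(H(s)-H(t))^2-1$. With $Q=\iint(H(s)-H(t))^2\d s\,\d t$ we obtain
\begin{align*}
F_n(Y)F_n(Z)\leq\Exp{-(Q-4\pi^2)/32}F_n(Y^*)F_n(Z^*).
\end{align*}
By continuity this remains true when some $t_i$ coincide. The pair $(Y^*,Z^*)$ is one of at most $4^n$ splittings of the $2n$ points into two sets of size $n$. Integration therefore gives $\PP(Q\geq\lambda)\leq4^n\Exp{-\beta(\lambda-4\pi^2)/32}$.

For $f\in C^1(\T)$ we have $|\sum_Yf-\sum_Zf|=|\int f'H|\leq C_f\sqrt Q$. So, for each $\varepsilon>0$, the bounded variable $n^{-1}\sum_Yf$ lies within $\varepsilon$ of its median outside an event of probability $\Exp{-cn^2}$. The same then holds with its mean $\int f\d\nu_n$, which tends to $\int f\d\nu$. Finitely many such $f$ determine a neighbourhood of $\nu$ inside $\mathcal U$.

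\paragraph{Proof of Proposition \ref{poly}}
If $p$ has $l\leq n$ factors, then
\begin{align}\label{poisson}
\log|p(t+\im y)|=\frac{ly}2+P_y*\log|p|(t),\qquad y>0,
\end{align}
and $|p(t+\im y)|$ increases with $|y|$. Since $P_y$ is even and $V\in C^{1,\alpha}$, we have $|P_y*V-V|\leq Cy$.

Write $W_h(t)=(1-b)^2|1-b\Exp{\im t}|^{-2}$, where $0<b<1$ and $(1-b)^2=bh^2$. Convolving $\log W_h$ with $P_y$ replaces $b\Exp{\im t}$ by $b\Exp{-y+\im t}$. This multiplies $|1-b\Exp{\im t}|$ by at most $1+by/(1-b)\leq1+y/h$. Hence $\log W_h\leq P_y*\log W_h+2ny$.

It follows that, for a suitable $C_2\geq1$ and $N=C_2n$, the function $v=\beta(\log f-m)+\gamma\log W_h-\log C_2$ lies in $\mathcal S_N$ and satisfies $N\int\Exp v\d\mu=1$. Admissibility, together with $-\log W_h(t)\leq2\log(2+n|t|)$, gives \eqref{upper}.

For the second part take $\gamma=1$ and $h=1/n$. If $|t|\leq y=2D/n$, then $P_y(t-x)\leq C_D\min(n,1/(nx^2))$. So the Poisson integral at $t+\im y$ of the right side of \eqref{upper}, extended periodically, is at most $C_D$. By \eqref{poisson} and monotonicity in $|y|$, the entire function
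\begin{align*}
p(z)\exp\big(-m-n(V(0)+V'(0)z)/2\big)
\end{align*}
is bounded by $C_D$ on the square $|\Re z|,|\Im z|\leq2D/n$. By Cauchy's estimate its derivative is at most $C_Dn$ on $[-D/n,D/n]$. On that interval $\exp(-n(V(t)-V(0)-V'(0)t)/2)$ is bounded and has derivative $O(n)$. Thus $f\Exp{-m}$ is bounded there by $C_D$ and has Lipschitz constant at most $C_Dn$. Raising to the power $\beta$ gives \eqref{holder}.

\paragraph{Proof of Proposition \ref{limit}}
Take $A=5$. By \eqref{ll} the variables $S_n(\im)$ are tight, so the Nevanlinna functions $S_n$ are tight for locally uniform convergence. We pass to a subsequence and, by Skorokhod's theorem, assume that $S_n\to S$ almost surely. The representing measures converge vaguely. So the representing measure of $S$ is the counting measure of a configuration $X$, possibly with multiplicities. In \eqref{ll} let $n\to\infty$, then $r\to0$, and then let $\mathcal K$ increase. With probability at least $1-CL^{-3}$ we get
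\begin{align}\label{lllimit}
|S(\zeta)-\im\pi|\leq C\,\frac{\log(L+|\zeta|)}{\Im\zeta},\qquad\Im\zeta\geq1 .
\end{align}

To prove (R), let $a\geq2$ and $b=\log(L+a)$. By \eqref{lllimit}, each unit interval in $[-2a,2a]$ contains $O(b)$ points, and $\sum_{|x_k|>2a}a/x_k^2=O(b)$. Hence $\#(X\cap[0,a))$ differs by $O(b^2)$ from
\begin{align*}
\sum_kP_1*1_{[0,a]}(x_k)=\frac1\pi\int_0^a\Im S(x+\im)\,\d x .
\end{align*}
Moving the path of integration to the other three sides of the rectangle $[0,a]\times[1,a]$, we find $\int_0^a(S(x+\im)-\im\pi)\,\d x=O(b^2)$. So $\#(X\cap[0,a))=a+O(b^2)$. The same holds for $[-a,0)$, and (R) follows.

By (R), the sum $\pv\sum_k(x_k-\zeta)^{-1}$ converges, and comparison with $x_k=k$ shows that it tends to $\im\pi$ along the imaginary axis. It has the same representing measure as $S$, which also tends to $\im\pi$ there. The two functions are therefore equal.

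To prove (G), choose $R$ so that $\pm R\notin X$ almost surely. This excludes only countably many values. For large $n$ the rescaled ensemble has as many points in $B$ as $X$ does, say $l$, and these points converge. Let $S_{n,B}$ be defined like $S_n$, but omitting from $p$ the factors of these $l$ points. Then $S_{n,B}\to S_B$ in the upper half-plane. These Nevanlinna functions have no poles near $\overline B$, so the convergence is also uniform on $\overline B$.

Given $l$ and the points outside $B$, the points in $B$ have a density with respect to $\mu_n^{\otimes l}$, where $\mu_n$ is the image of $n\rho\,\mu/w(0)$ under $t\mapsto n\rho t$. Up to normalization and a uniform factor $1+o(1)$, this density is \eqref{gibbs} with $S_{n,B}$ in place of $S_B$. Here we use $2\sin(t/2)/t\to1$ and $n(V(t)-V(0)-V'(0)t)\to0$ for $t=O(1/n)$.

Since $\mu_n\to\d x$ in total variation on $B$, these conditional laws converge almost surely, in total variation, to the law \eqref{gibbs}. Testing against bounded continuous functions of $(l,S_B)$ and of the points in $B$ gives (G), because $S_B$ and $X\setminus B$ determine each other. Averaging the conditional laws gives convergence in total variation on $B$.
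\end{appendices}

\end{document}
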